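\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\K{{\mathbb K}}\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}\def\cE{{\mathcal E}}\def\cN{{\mathcal N}}\def\fA{{\mathfrak A}}
\def\one{{\mathbf 1}}
\def\<{\langle}\def\>{\rangle}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\Ga{\Gamma}
\def\sig{\sigma}\def\ep{\epsilon}\def\lam{\lambda}\def\La{\Lambda}
\def\ol{\overline}\def\wtil{\widetilde}\def\what{\widehat}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Comm}{Comm}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tv}{Tv}\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\PSL}{PSL}
\def\Step#1{\smallskip\noindent\emph{#1}}

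\begin{document}

\title{Automorphism groups and abstract commensurators of the finite type Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an Artin group of type $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ or $H_4$,
with centre $Z$. We show that every isomorphism between finite index subgroups of $A/Z$
is induced by inner automorphisms, graph automorphisms and the inversion. This completes
the determination of $\Aut(A)$ and $\Comm(A/Z)$ for the irreducible Artin groups of
finite type, and the classification of these groups up to commensurability. The proof
combines Hodge theory with the Lawrence--Krammer representation.
\end{abstract}

\maketitle

Let $S$ be a finite set, with numbers $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ assigned
to its pairs of distinct elements. The corresponding \emph{Artin group} is
\[
A=\<\,S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}
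\ \text{ whenever } m_{st}<\infty\,\>,
\]
and its \emph{rank} is $n=|S|$. Making each generator an involution gives the Coxeter
group $W$. One says that $A$ has \emph{finite type} if $W$ is finite, and is
\emph{irreducible} if the Coxeter graph, whose edges are the pairs with $m_{st}\geq3$,
is connected. When both conditions hold, the centre $Z$ of $A$ is infinite cyclic.

The evident automorphisms of $A$ are the inner ones, the \emph{graph automorphisms}
given by symmetries of the labelled graph, and the \emph{inversion}
$\ep:s\mapsto s^{-1}$. We call their products \emph{standard}. The \emph{abstract
commensurator} $\Comm(G)$ of a group $G$ consists of the isomorphisms between finite
index subgroups of $G$, two of them being identified if they agree on a finite index
subgroup.

Dyer and Grossman \cite{DG} computed $\Aut(A)$ in type $A_n$, and rank two is treated
in \cite{GHMR}. Charney and Crisp \cite{CC} computed $\Aut(A)$ and $\Comm(A/Z)$ in
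types $A_n$, $B_n$, $\wtil A_{n-1}$ and $\wtil C_{n-1}$, $n\geq3$, by viewing $A/Z$ as
a finite index subgroup of a mapping class group. We treat all the other irreducible
finite types.

\begin{thm}\label{main}
Let $A$ be of type $D_n$ $(n\geq4)$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ or $H_4$.
\begin{itemize}
\item[(i)] Every isomorphism between finite index subgroups of $A/Z$ is induced by a
standard automorphism, and
\[\Comm(A/Z)\cong\Aut(A/Z)\cong (A/Z)\rtimes\Out(A/Z).\]
\item[(ii)]
\begin{itemize}
\item[(a)] $\Out(A)\cong\Out(A/Z)\cong C_2$ in types $E_6$, $E_7$, $E_8$, $H_3$, $H_4$,
and $D_n$ with $n$ odd.
\item[(b)] $\Out(A)\cong\Out(A/Z)\cong C_2\times C_2$ in type $D_n$ with $n\geq6$ even.
In type $D_4$ both groups are $\Sym(3)\times C_2$.
\item[(c)] $\Out(A)\cong(\Z\rtimes C_2)\times C_2$ and $\Out(A/Z)\cong C_2\times C_2$
in type $F_4$.
\end{itemize}
\item[(iii)] No irreducible finite type Artin group of another type is commensurable
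with $A$.
\end{itemize}
\end{thm}

In type $D_4$, parts (i) and (ii) are due to Soroko \cite{So}. Part (ii) is due to
Castel and Paris \cite{CaP} in type $D_n$, $n\geq6$, and to Paris and Soroko \cite{PS2}
in type $D_5$. These papers use mapping class groups. The six exceptional types were the
remaining finite type cases of \cite[Problem 7.2]{PS1}, and to our knowledge (i) is new
in every type but $D_4$. Part (iii) was proved in \cite{CuP,So} except for the pairs
$(D_n,E_n)$, $n=6,7,8$, and $(F_4,H_4)$. By the reduction to the irreducible case in
\cite{CuP}, it finishes the commensurability classification of all finite type Artin
groups.

The main step is a rigidity theorem for the complement $M$ of the reflecting hyperplanes
of $W$ in complex projective space. The group $\pi_1(M)$ has finite index in $A/Z$.

\begin{thm}\label{rigid}
Let $A$ be as in Theorem \ref{main} and let $Y$ be a smooth connected complex
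quasi-projective variety. Every isomorphism of $\pi_1(Y)$ onto a finite index subgroup
of $\pi_1(M)$ is induced by a regular map $Y\to M$, or by such a map followed by
complex conjugation.
\end{thm}

In Section \ref{S2} we construct a regular map which agrees with the given isomorphism
in certain free quotients. This starts from work of Arapura and Catanese \cite{Ar,Cat},
and uses the class of a diagonal to recognise punctures, an idea from anabelian geometry
\cite{Mo}. In Sections \ref{S3} and \ref{S4} we show that agreement in these quotients
is enough. Here we use Krammer's method \cite{Kr} of reading the Garside infimum from a
matrix, and the first order term of the Lawrence--Krammer representation, studied by
Marin \cite{Ma}. Sections \ref{S5} and \ref{S6} deduce Theorem \ref{main}.

We do not settle the affine types omitted from \cite{CC}. The argument of Section
\ref{S3} needs a Garside element and a finite root system.

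\section{Parabolic subgroups and pencils}\label{S1}

\noindent{\bf Notation.} From now on $A$ is as in Theorem \ref{main}, with positive
monoid $A^+$ and Garside element $\Delta$. Let $\cA$ be the set of reflecting
hyperplanes in the complexified reflection representation $V$, and let $\al_H$ be a
root of $H\in\cA$, viewed as a linear form. The pure group $P=\ker(A\to W)$ is the
fundamental group of $V\setminus\bigcup H$, and $\ol P=P/\<\Delta^2\>=\pi_1(M)$.
Complex conjugation induces $\ep$. The winding numbers of the $\al_H$ give the
abelianisation map $\lk:P\to\Z^\cA$.

A \emph{flat} is the set $X\subset\cA$ of all hyperplanes containing some subspace of
$V$. It has the rank and type of the corresponding reflection group, and $1_X\in\Z^\cA$
is its indicator function. A \emph{parabolic subgroup} $Q$ is a conjugate of the subgroup
generated by some $J\subset S$. Its \emph{colour} is the flat $X$ of its image in $W$.
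We write $z_Q$ for the corresponding conjugate of $\Delta_J^2$, so $\lk(z_Q)=1_X$. A
\emph{braid reflection} is a conjugate of an element of $S$, and a \emph{standard pair}
is a conjugate of a pair of distinct elements of $S$. We use the following facts.

\begin{itemize}
\item[(P1)] Parabolic subgroups of the same colour $X$ are conjugate under $P$
\cite[\S2]{GM}. Forgetting the hyperplanes outside $X$ defines a map $r_X:P\to P_X$
onto the pure group of $X$. It is an isomorphism on $Q\cap P$ for each $Q$ of colour $X$.
\item[(P2)] Every $g\in A$ lies in a smallest parabolic subgroup, its \emph{closure},
which is shared by the nonzero powers of $g$. The normaliser of $Q$ is the centraliser
of any nonzero power of $z_Q$. If $Q,Q'$ are irreducible and nonzero powers of
$z_Q,z_{Q'}$ commute, then $Q,Q'$ are simultaneously conjugate to standard parabolic
subgroups which are nested or commute (\cite{CGGW}, see Theorem 2.2 there and its proof).
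\item[(P3)] Finite index subgroups of $A/Z$ have trivial centraliser \cite{CuP}. So two
homomorphisms from a subgroup $\Ga$ of $A/Z$ to $A/Z$ are equal if they agree on a
finite index subgroup of $\Ga$ whose image has finite index.
\end{itemize}

A \emph{pencil} is an irreducible flat $X$ of rank two; it has $m_X\in\{3,4,5\}$
hyperplanes. Linear projection gives a map $\pi_X:M\to C_X$, where $C_X$ is $\PP^1$
minus $m_X$ points. We write $r_X$ also for the induced surjection
$\ol P\to\Pi_X=\pi_1(C_X)$. The fibres of $\pi_X$ are smooth and connected, so its
kernel is finitely generated \cite[Lemma 1.5]{No}. Since the Coxeter graph is connected,
the pencils separate the points of $M$, and the groups $H^1(C_X;\Z)$ generate
$H^1(M;\Z)$.

\begin{lemma}\label{units}
Let $F_1,F_2:Y\to M$ be regular maps with $F_1^*$ injective on $H^1$ and
$F_2^*=\pm F_1^*$ on $H^1$. Then the sign is $+$ and $F_1=F_2$.
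\end{lemma}

\begin{proof}
A regular unit on $Y$ is determined up to a constant by its class in $H^1(Y)$. Take a
coordinate on some $C_X$ omitting $0,1,\infty$, and let $u_1,u_2$ be its pullbacks. Then
$u_2=cu_1^{\pm1}$ and $1-u_2=c'(1-u_1)^{\pm1}$, with $u_1$ nonconstant. This forces the
sign $+$ and $u_1=u_2$.
\end{proof}

\begin{lemma}\label{extend}
Let $\iota$ map the braid reflections of an Artin group $A'$ into a group $G$. Suppose
that for each standard pair $(\sig,\tau)$ the elements $\iota\sig,\iota\tau$ satisfy the
braid relation of $\sig,\tau$, and
$\iota(\sig^{\pm1}\tau\sig^{\mp1})=(\iota\sig)^{\pm1}(\iota\tau)(\iota\sig)^{\mp1}$.
Then $\iota$ extends to a homomorphism $\theta:A'\to G$.
\end{lemma}

\begin{proof}
Define $\theta$ by $\theta(s)=\iota(s)$ on the generators. If
$\iota(gsg^{-1})=\theta(gsg^{-1})$ for all $s$, the hypothesis on the pairs
$(gtg^{-1},gsg^{-1})$ gives the same statement for $gt^{\pm1}$ in place of $g$.
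\end{proof}

We shall also use \emph{averaging}. Let $N_0$ be a finite index normal subgroup of a
group $N$, and $\delta:N_0\to\Q$ a homomorphism. Put $\delta(g)=\delta(g^k)/k$ when
$g^k\in N_0$. The mean of $\delta$ over the conjugates of $g$ by $N/N_0$ is a
homomorphism on $N$, being a multiple of the composite of $\delta$ with the transfer.

\section{Realising an isomorphism on the pencils}\label{S2}

\begin{lemma}\label{torelli}
Let $J_1,J_2$ be structures of hyperbolic algebraic curve on a punctured surface $C$.
Suppose that, for every finite cover of $C$, they give the same Hodge decomposition of
the first cohomology of its compactification. Then some isomorphism
$(C,J_1)\to(C,J_2)$ is homotopic to the identity.
\end{lemma}

\begin{proof}
Consider a cofinal tower of Galois covers, of genus at least two and ramified over every
puncture. By Riemann's bilinear relations the two orientations agree. By Torelli's
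theorem, each compactified cover admits an isomorphism from $J_1$ to $J_2$ acting by
$\pm1$ on homology. It commutes with the deck group, because automorphisms act
faithfully on homology. So it descends to an isomorphism $b:(C,J_1)\to(C,J_2)$, and $b_*$
induces an inner automorphism of the deck group. There are finitely many possible $b$,
so one of them serves for a cofinal set of covers. Free groups are conjugacy separable,
so $b_*$ fixes each conjugacy class of $\pi_1(C)$. It is therefore inner \cite{Gr}.
\end{proof}

\begin{prop}\label{pencils}
Let $Y$ be as in Theorem \ref{rigid} and $\varphi:\pi_1(Y)\to\Ga$ an isomorphism onto a
finite index subgroup of $\ol P$. After replacing $\varphi$ by $\ep\varphi$ if
necessary, there is a regular map $F:Y\to M$ such that $r_XF_*$ is conjugate to
$r_X\varphi$ for every pencil $X$.
\end{prop}

\begin{proof}
\emph{Step 1: curves.} The map $r_X\varphi$ has finitely generated kernel, and its image
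$\Ga_X$ has finite index in $\Pi_X$. All characters of $\Ga_X$ have nonzero $H^1$. By
Arapura's theorem \cite[Proposition V.1.7]{Ar}, their pullbacks to $Y$ all come from one
regular surjection $Y\to B_X$, with connected generic fibre, onto a hyperbolic curve. We
now argue as in \cite{Cat}. Give $B_X$ the orbifold structure defined by the multiple
fibres. The kernel of $\pi_1(Y)\to\pi_1^{\rm orb}(B_X)$ is finitely generated. Its image
in $\Ga_X$ is normal and lies in the commutator subgroup. A finitely generated normal
subgroup of infinite index in a Fuchsian lattice is trivial. Applying this twice, we see
that $r_X\varphi$ factors through $\pi_1^{\rm orb}(B_X)$, and then that
$\pi_1^{\rm orb}(B_X)\cong\Ga_X$. In particular $B_X$ is an affine curve without
orbifold points.

\Step{Step 2: diagonals.} Call $(X,H_0,w)$ \emph{admissible} if $X$ is a pencil,
$H_0\in X$, $w$ is the reflection in a hyperplane $H$ orthogonal to $H_0$, and
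$wX\neq X$. The Coxeter graph is a tree with at least three vertices, so every pencil
occurs in an admissible triple. Take the coordinate $u=\be/\al_{H_0}$ on $C_X$, where
$\be$ is another root of $X$. Then $u-u\circ w$ is a nonzero multiple of
$\al_H/\al_{H_0}$. Hence $(\pi_X,\pi_Xw):M\to C_X\times C_X$ is dominant and misses the
diagonal.

The reflection $w$ gives an isomorphism $j:\Pi_{wX}\to\Pi_X$, defined up to inner
automorphisms; fix any choice. Let $\La$ have finite index in $\Ga_X\cap j\Ga_{wX}$, and
let $C_\La,B_\La,B'_\La$ be the corresponding covers of $C_X,B_X,B_{wX}$. Let $\Ga_\La$
be the preimage in $\Ga$ of $\La\times\La$ under $(r_X,jr_{wX})$. The class of the
diagonal of $C_\La$ is, up to sign, the intersection form
\[\omega\in H^1(\La;\Q)\otimes H^1(\La;\Q)=H^2(\La\times\La;\Q).\]
It vanishes on the cover of $M$ with group $\Ga_\La$. So it vanishes on $\Ga_\La$, and
on the corresponding cover $Y_\La$ of $Y$.

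The map $Y_\La\to B_\La\times B'_\La$ is dominant. Otherwise it would be zero on $H^2$,
whereas $d\log u\wedge d\log(u\circ w)$ is nonzero in the cohomology of each finite
cover of $M$. Taking a multisection and using the transfer, we see that $\omega$
vanishes on a dense Zariski open subset of $B_\La\times B'_\La$. It is therefore a
combination of classes of divisors, and extends to a class of type $(1,1)$ on the
product of the compactifications.

In particular the punctures of $B_\La$ lie in the radical of $\omega$, for every $\La$.
A nontrivial nonperipheral loop of $C_X$ has a power which lifts to a nonseparating
simple curve in some finite cover \cite{Sc}, and this lift stays outside the radical in
further covers. So the isomorphism $\pi_1(B_X)\cong\Ga_X$ sends peripheral elements to
peripheral elements, and is induced by a homeomorphism onto a cover of $C_X$. The same
holds for $B_{wX}$. We thus get two complex structures $J,J'$ on $C_\La$. On the closed
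surface, $\omega$ is nondegenerate and has type $(1,1)$ both for $J\times J$ and for
$J\times J'$. So the two Hodge decompositions coincide, and Lemma \ref{torelli} applies.

Let $\tau_X:\Ga_X\to\PSL_2(\R)$ uniformise $B_X$. We have shown that
\begin{equation}\label{transport}
\tau_X\circ j\ \text{ and }\ \tau_{wX}\ \text{ are conjugate in $\PSL_2(\R)$ on a finite
index subgroup.}
\end{equation}

\Step{Step 3: the complex structure is the usual one.} Comparing two choices of $j$ in
\eqref{transport} shows that $\tau_X$ is invariant, up to conjugacy and on a finite
index subgroup, under each inner automorphism of $\Pi_X$.

If $m_X\geq4$, the same is true of the automorphisms induced by any reflection $s$ in a
hyperplane $H_0\in X$. Indeed, $X$ lies in a flat of type $B_3$ or $H_3$ containing a
reflection $w$ with $(X,H_0,w)$ admissible. (In type $F_4$ the two ends of the graph
serve for the two classes of $s$.) That flat also contains the reflection $w'=-sw$. Now
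$w'w$ acts on $C_X$ as $s$ does, and $(wX,H_0,w')$ is admissible. Apply
\eqref{transport} twice.

The conjugating elements are unique. So $\tau_X$ extends to a discrete, faithful and
type preserving representation of $\Pi_X$ if $m_X=3$, and of the orbifold group of the
quotient of $C_X$ by the dihedral group of $X$ if $m_X\geq4$. These are triangle groups,
of signatures $(\infty,\infty,\infty)$, $(2,\infty,\infty)$ and $(2,5,\infty)$, and so
they are rigid. We obtain a regular map $F_X:Y\to C_X$ and a sign $e_X$, such that
$r_X\varphi$ is induced by $F_X$ if $e_X=1$ and by its conjugate if $e_X=-1$. By
\eqref{transport}, $e_{wX}=e_X$ for admissible triples.

\Step{Step 4: assembling the maps.} The pencils generate $H^1(M;\Z)$. So there are units
$f_H$ on $Y$ such that the class of $f_H/f_K$ is the pullback by $\varphi$ of the class
of $\al_H/\al_K$, for all $H,K$. For $H,K\in X$, the function $(f_H/f_K)^{e_X}$ is
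proportional to $(\al_H/\al_K)\circ F_X$.

Take an admissible triple, with $H$ and $u$ as in Step 2. Suppose that $e_X=1$;
otherwise invert all the $f_K$. The functions $\xi=u\circ F_X$ and
$\xi'=u\circ w\circ F_{wX}$ are algebraically independent, by Step 2. For
$K\in X\setminus\{H_0\}$ let $p$ be the value of $u$ on $K$. The hyperplanes $H,K,wK$ are
distinct members of a pencil $X_K$. So $f=f_H/f_{H_0}$ satisfies
\[
f=a(\xi-p)+b(\xi'-p)\qquad\text{or}\qquad \frac1f=\frac a{\xi-p}+\frac b{\xi'-p},
\]
with $ab\neq0$, according as $e_{X_K}$ is $1$ or $-1$. There are at least two values of
$p$. Comparing the zero sets in the $(\xi,\xi')$ plane shows that the first case always
holds, and that
\begin{equation}\label{diff}
f_H/f_{H_0}\ \text{ is proportional to }\ \xi-\xi'.
\end{equation}
Thus $e_{X_K}=e_X$. It follows that, in any chamber, adjacent edges of the Coxeter graph
give pencils of the same sign. Adjacent chambers share such a pencil, so all signs agree.
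We may assume that they are $1$.

Rescale the $f_s$, $s\in S$, so that $f_s/f_t=(\al_s/\al_t)\circ F_X$ for each edge
$X=\{s,t\}$ of the tree. Define $F:Y\to V$ by $\al_s\circ F=f_s$. Call a chamber
\emph{good} if $f_K$ is proportional to $\al_K\circ F$ for each of its walls $K$, and
$F_X=\pi_XF$ for each of its edges $X$. The fundamental chamber is good.

Cross a wall $H$ of a good chamber, by the reflection $w$. The new edges are the $wX$.
Either $wX=X$, or $X$ is spanned by walls $H_0,K$, with $H$ adjacent to $K$ and
orthogonal to $H_0$. In the latter case take $\be=\al_K$. The pencil $X_K$ is an edge of
the good chamber, so $\xi'=\lam\,(w\be/\al_{H_0})\circ F$ for a constant $\lam$. By
\eqref{diff}, $(\be-\lam w\be)\circ F$ is proportional to $\al_H\circ F$. As
$\be\circ F$ and $\al_H\circ F$ are linearly independent, $\lam=1$. So the new chamber
is good. Hence all chambers are good, and $F$ gives the required map to $M$.
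\end{proof}

\section{The Lawrence--Krammer representation and braid reflections}\label{S3}

In this section $\Ga<P$ is a finite index normal subgroup of $A$, and $\psi:\Ga\to P$ is
a homomorphism with $\lk\circ\,\psi=\lk$. We prove the following.

\begin{prop}\label{reflections}
For each braid reflection $\sig$ there is a unique braid reflection $\iota\sig$, of the
same colour, such that $\psi(\sig^{2k})=(\iota\sig)^{2k}$ whenever $\sig^{2k}\in\Ga$.
\end{prop}

Put $\what A=A$ in types $D$ and $E$. In types $F_4,H_3,H_4$ let $\what A$ be the Artin
group of type $E_6,D_6,E_8$ respectively. Folding embeds $A$ in $\what A$, sending each
generator to a product of one or two commuting generators. It preserves $\Delta$ and
divisibility \cite{Cr}. Each $H\in\cA$ corresponds to a set $\Phi_H$ of one or two
orthogonal positive roots of $\what A$, and these sets partition the $N$ positive roots.
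For a flat $X$ put $\Phi_X=\bigcup_{H\in X}\Phi_H$.

We use the Lawrence--Krammer representation $\rho$ of $\what A$ \cite{Kr,CW,Di}, in the
normalisation of \cite[\S3]{Pa}. It has a basis $e_\be$ indexed by the positive roots and
coefficients in $\C[x^{\pm1},y^{\pm1}]$. It is given by
$\rho(s)e_\be=\phi_se_\be+xT(s,\be)e_{\al_s}$, where
\[
\phi_se_\be=0,\quad ye_{\be-\al_s},\quad e_\be,\quad(1-y)e_\be+e_{\be+\al_s}
\quad\text{for}\quad\<\al_s,\be\>=2,\ 1,\ 0,\ -1.
\]
The polynomials $T(s,\be)\in\Q[y]$ are invariant under graph automorphisms, and are
divisible by $y-1$ unless $\be=\al_s$. For $t\neq s$ one has
\[T(s,\al_s)=y^2,\qquad T(s,\al_t)=0,\qquad T(s,\al_s+\al_t)=y^2(y-1).\]
The operator $q_s=(\rho(s)-1)(\rho(s)+y)$ has rank one, with image spanned by
$e_{\al_s}$.

Let $\Omega$ be an algebraic closure of $\K=\C(x,y)$, and extend the $x$-adic valuation
$v$ to $\Omega$. The \emph{slopes} of a matrix are the valuations of its eigenvalues.
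Put $\one=\sum e_\be$.

\begin{lemma}\label{positive}
\begin{itemize}
\item[(i)] A submonoid of $A$ on which $v(\rho(g)\one)$ is bounded below is conjugate
into $A^+$.
\item[(ii)] Suppose that $g\in P$, that $\lk(g)=k1_X$ with $k>0$, and that the slopes of
$\rho(g)$ on some invariant subspace containing $\one$ are nonnegative. Then the closure
of $g$ has colour $X$.
\end{itemize}
\end{lemma}

\begin{proof}
For positive $a$, and for $x=0$ and $0<y<1$, the matrix $\rho(a)$ has nonnegative
entries, and it kills $\one$ if and only if $\Delta$ divides $a$. This is the main step
in the proof of faithfulness; see \cite[\S4]{Pa} or \cite[\S4]{CW}. Now $\det\rho(s)$ is
$x$ times a unit of $\C[y^{\pm1}]$, and $\Delta$ has length $N$. So $x^{-1}\rho(\Delta)$
is invertible over $\C[x,y^{\pm1}]$. Therefore $v(\rho(g)\one)$ is the largest $p$ with
$g\in\Delta^pA^+$.

A submonoid as in (i) thus has a greatest lower bound $b$ in the prefix lattice of $A$.
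For $g$ in the submonoid, $b$ is a prefix of $gb$; that is, $b^{-1}gb\in A^+$.

In (ii), the Cayley--Hamilton theorem lets us apply (i) to the powers of $g$. So we may
assume that $g$ is a positive word, involving exactly the generators in $J\subset S$.
The gallery of this word crosses precisely the hyperplanes of $X$, and the reflections in
these generate $W_J$. So $g$ lies in a parabolic subgroup of colour $X$. By its winding
numbers it lies in no smaller one.
\end{proof}

Fix a large irrational number $\kappa$. Put $x=e^{(\kappa-4)h/2}$ and $y=e^h$, and so
embed $\Omega$ in the field of Puiseux series in $h$. At $h=0$, $\rho$ becomes the
permutation representation on $\cE=\bigoplus\C e_\be$, where we identify $e_{-\be}$ with
$e_\be$. Define an inner product $B$ on $\cE$ by $B(e_\be,e_\be)=\kappa$ and
$B(e_\be,e_\ga)=|\<\be,\ga\>|$ for $\be\neq\pm\ga$. For $g\in P$,
\begin{equation}\label{first}
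\rho(g)=1+h\sum_\be\lk_\be(g)\,t_\be+O(h^2),\qquad
t_\be=1-s_\be+B(e_\be,\cdot)\,e_\be,
\end{equation}
where $s_\be$ is the reflection and $\lk_\be=\lk_H$ for $\be\in\Phi_H$. Indeed, the first
order term is additive in $g$ and equivariant under the Weyl group of $\what A$, and any
two roots are conjugate, up to signs, to two simple roots. So it suffices to evaluate
$\rho(s^2)=y+(1-y)\rho(s)+q_s$ on the vectors $e_{\al_t}$.

The same expansion holds for $\rho\psi(g)$. An eigenvalue $1+\lam h+o(h)$ is said to have
\emph{order} $\lam$. By the eigenvalues, orders and slopes of $g\in\Ga$ we mean those of
$\rho\psi(g)$. For other $g\in P$ we pass to a power $g^k\in\Ga$ and divide the orders and
slopes by $k$. Eigenspaces over $\Omega$ are always generalised eigenspaces. A subspace
$U\subset\Omega^N$ has a \emph{limit} $U_0\subset\cE$ at $h=0$, of the same dimension. If
$U$ is invariant under $\rho\psi(g)$, then $U_0$ is invariant under the first order term
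in \eqref{first}, and the eigenvalues of that term on $U_0$ are the orders of $g$ on $U$.

For a flat $X$ put $t_X=\sum_{\be\in\Phi_X}t_\be$, and let $\cE_X$ be the span of the
$e_\be$, $\be\in\Phi_X$. The operator $t_X$ is self-adjoint. As $\kappa\to\infty$ its
eigenvalues are large on $\cE_X$ and bounded on $\cE_X^\perp$. So the orthogonal
projection $p_X$ onto $\cE_X$ is a polynomial in $t_X$. The reflection
$w_K=\prod_{\be\in\Phi_K}s_\be$ is a polynomial in $t_K$.

Fix a braid reflection $\sig$ of colour $H$. Let $\fA$ be the algebra generated by the
$t_X$ for all flats $X\ni H$. Each such $X$ is the colour of some $Q\ni\sig$, and $z_Q$
commutes with $\sig$. So the limit of a subspace invariant under the centraliser of
$\sig$ in $\Ga$ is an $\fA$-module. Filtering $\Omega^N$ by sums of eigenspaces, we see
that \emph{the multiplicities of the eigenvalues of $\sig^2$ are obtained by grouping
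together the dimensions of irreducible $\fA$-constituents of $\cE$ on which $t_H$ has
the same value.}

On $\cE_H$ we have $t_H=\kappa$. The complement $\cE_H^\perp$ splits under the $s_\al$,
$\al\in\Phi_H$, into $\fA$-modules $\cE^\pm$ or $\cE^{\pm\pm}$. On each of these $t_H$ is
twice the number of minus signs.

\begin{lemma}\label{modules}
\begin{itemize}
\item[(i)] In types $D_n,E_6,E_7,E_8$, the modules $\cE^-,\cE^+$ are irreducible. Their
dimensions are $(2n-4,n^2-3n+3)$, $(10,25)$, $(16,46)$, $(28,91)$.
\item[(ii)] In type $F_4$ with $|\Phi_H|=1$, the part of $\cE$ fixed by the graph
automorphism of $E_6$ has constituents of dimensions $1,7,16$ or $1,7,13,3$.
\item[(iii)] In types $H_3,H_4$, the modules $\cE^{++},\cE^{-+},\cE^{+-},\cE^{--}$ are
irreducible. Their dimensions are $(14,6,6,2)$ and $(68,22,22,6)$.
\item[(iv)] If $X$ has type $I_2(5)$ or $H_3$, then $\cE_X$ is irreducible under the
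$t_K$, $K\in X$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $\cE^\pm$ or $\cE^{\pm\pm}$ is the direct sum of its \emph{blocks}, its
intersections with the $\cE_X$ for rank two flats $X\ni H$. Because $p_X\in\fA$, a
submodule and its orthogonal complement are both sums of their intersections with the
blocks. Also $w_K\in\fA$ if $H$ and $K$ span a flat of type $A_1\times A_1$.

(i) The blocks are lines. The $w_K$ permute the pencils through $H$ transitively, which
settles $\cE^-$. The other blocks of $\cE^+$ are the lines $\C e_\be$ with $\be$
orthogonal to $\Phi_H$. Each of these fails to be orthogonal to the block of some pencil.

(ii) Use the usual orthonormal coordinates $u_i$ for $F_4$, with $\al_H=u_1+u_2$, and
write $[\al_K]=\sum_{\be\in\Phi_K}e_\be$. A long and a short root have $B$-product $0$ if
they are orthogonal and $2$ otherwise. There are $4$, $6$ and $3$ flats through $H$ of
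types $A_2$, $A_1\times A_1$ and $B_2$, and the $w_K$ are transitive on each family. The
fixed part of $\cE^-$ has seven blocks. They are lines, and $[u_1+u_3]-[u_2-u_3]$ is not
orthogonal to $[u_1]-[u_2]$, so this part is irreducible. In the fixed part of $\cE^+$
the blocks of the three families have dimensions $1,1,2$. The block spanned by $[u_3]$ is
non-orthogonal to a block of each of the other two families. So one irreducible summand
contains the ten lines and meets each plane. Its complement is zero, or is irreducible of
dimension $3$.

(iv) Here a submodule is the sum of its intersections with the planes $\cE_K$, and these
are permuted transitively. For $I_2(5)$, the set $\Phi_X$ consists of the sides and
diagonals of a pentagon, and $\Phi_K$ is a side together with the parallel diagonal. As
$\kappa\to\infty$, the operators $\kappa^2p_Kp_{K'}p_K$ on $\cE_K$ tend to
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ or
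$\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$, depending on $K'$. These do
not commute, so $\cE_K$ does not split. The case of $H_3$ follows.

(iii) Begin with $H_3$. Write $[\be]=e_\be$, and fold the simple roots of $D_6$ as
\[
\Phi_H=\{u_1-u_2,\,u_3-u_4\},\quad\{u_2-u_3,\,u_5-u_1\},\quad
\Phi_K=\{u_3+u_4,\,u_6-u_5\}.
\]
The hyperplanes orthogonal to $H$ are $K$ and $K'$, where
$\Phi_{K'}=\{u_1+u_2,u_5+u_6\}$. The pencils through $H$ are $X_1,X_2,w_KX_1,w_KX_2$.
Here $\Phi_{X_1}$ consists of the differences of $u_1,\dots,u_5$, and $\Phi_{X_2}$ of the
differences within $\{u_1,u_2,-u_5\}$ and within $\{u_3,u_4,u_6\}$.

The two blocks of $\cE^{--}$ are lines exchanged by $w_K$, so it is irreducible.

Put $d(u)=[u_1-u]-[u_2-u]$. In $\cE^{-+}$ the blocks of $X_2$ and $w_KX_2$ are spanned by
$d(-u_5)$ and $d(-u_6)$, and that of $X_1$ by $d(u_5)$ and $d(u_3)+d(u_4)$. The products
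of the first two vectors with the last two are $(-2,4)$ and $(2,4)$. These are
independent, so $\cE^{-+}$ is irreducible. The same computation with $[u_3-u]-[u_4-u]$
deals with $\cE^{+-}$.

In $\cE^{++}$ the plane $\cE_K$ does not split, because the operators
$\kappa^2p_Kp_{X_i}p_K$ tend to the noncommuting matrices
$\left(\begin{smallmatrix}6&2\\2&4\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}2&2\\2&4\end{smallmatrix}\right)$. Modulo $\cE_H$, the blocks of
$X_1$ and $X_2$ have bases of orbit sums. The products of these with $[u_3+u_4]$,
$[u_5\pm u_6]$, $[u_1+u_2]$ are $(0,2,2)$, $(2,2,0)$, $(4,0,4)$ for $X_1$, and
$(0,2,2)$, $(2,2,0)$ for $X_2$. So the block of $X_2$ pairs nondegenerately with each of
$\cE_K$ and $\cE_{K'}$, and no nonzero vector in the block of $X_1$ is orthogonal to both.
Hence $\cE^{++}$ is irreducible.

In $H_4$, each rank two flat through $H$ lies in one of the fifteen flats $T\ni H$ of
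type $H_3$, and the $w_K$ permute these transitively. Since $p_T\in\fA$, irreducibility
follows from the case of $H_3$. The dimensions are obtained by counting roots.
\end{proof}

The coordinates above also give the action of the two reflections
$(s_{u_3+u_4},s_{u_6-u_5})$ of $\Phi_K$ in type $H_3$. Their nontrivial characters occur
with the following multiplicities.
\begin{equation}\label{table}
\begin{array}{c|ccc}
 &(-,+)&(+,-)&(-,-)\\\hline
\cE^{-+}&1&2&0\\
\cE^{+-}&2&1&1\\
\cE^{--}&1&0&0
\end{array}
\end{equation}
They act trivially on $\cE_H$.

The next observation is the reason for counting dimensions. An eigenvalue of a matrix in
$\mathrm{GL}_N(\C[x^{\pm1},y^{\pm1}])$ is an algebraic unit over that ring. If it is
fixed by $\mathrm{Gal}(\Omega/\K)$, it is therefore a multiple of a monomial $x^ay^b$.
Since $\kappa$ is irrational, $a$ and $b$ are then determined by the order. The same
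applies to products of eigenvalues.

\begin{lemma}\label{typeH}
In types $H_3$ and $H_4$, the slopes of $\sig^2$ are $2$ and $0$.
\end{lemma}

\begin{proof}
By Lemma \ref{modules}, the multiplicities of the eigenvalues of orders $0$, $2$, $4$,
$\kappa$ are respectively
\[
14;\quad 12\text{ or }6+6;\quad 2;\quad 2\text{ or }1+1
\]
in type $H_3$, and $68$; $44$ or $22+22$; $6$; $2$ or $1+1$ in type $H_4$. The Galois
group preserves multiplicities. In type $H_3$ it cannot exchange the spaces of orders $4$
and $\kappa$: by \eqref{table}, a commuting braid reflection of colour $K$ has two
eigenvalues on the first, and only its eigenvalue of order $0$ on the second. So the
Galois group preserves orders. Hence there are $\xi_\sig,\eta_\sig\geq0$ such that the
slopes are $2\pm\xi_\sig$ in order $\kappa$, $\pm\eta_\sig$ in order $2$, and $0$
otherwise. These numbers depend only on the $\Ga$-conjugacy class of $\sig$. Let $\xi$
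and $\eta$ be their maxima. We must show that $\xi=\eta=0$.

Choose a parabolic subgroup $Q_T\ni\sig$ whose colour $T$ has type $H_3$. The sum of the
eigenspaces of $z_{Q_T}$ of large order has limit $\cE_T$, and by Lemma
\ref{modules}(iv) it is a single eigenspace. We work inside this $30$-dimensional space,
with elements of $Q_T$, and use the notation of type $H_3$.

Suppose that $\eta_\sig>0$, and let $U_\pm$ be the eigenspaces of $\sig^2$ of order $2$
and slope $\pm\eta_\sig$. They have dimension $6$; in type $H_4$ this is because $p_T$
has rank $6$ on both modules of dimension $22$. Their limits are $\cE^{-+}$ and
$\cE^{+-}$ in some order, since by \eqref{table} $t_K$ has different traces on these two
modules. For $g\in\Ga\cap Q_T$ commuting with $\sig$ put
\[\chi(g)=\tfrac12\bigl(v\det(\rho\psi(g)|U_+)-v\det(\rho\psi(g)|U_-)\bigr).\]
If $\xi_\sig>0$, define $\chi'$ in the same way from the two lines of order $\kappa$.
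Thus $\chi(\sig^2)=6\eta_\sig$ and $\chi'(\sig^2)=\xi_\sig$, and both functions vanish on
$z_{Q_T}$. We now estimate them on other elements which commute with $\sig$.

\Step{A commuting braid reflection $\tau\neq\sig$.} By \eqref{table},
$|\chi(\tau^2)|=\frac12\eta_\tau|(1-2)-(2-1)|\leq\eta$, and $\chi'(\tau^2)=0$.

\Step{The element $z_Q$, where $Q\ni\sig$ has colour a pencil $X$.} We have
\[
\chi(z_Q)=\tfrac12\sum_U\lam_U\bigl(\dim U\cap U_+-\dim U\cap U_-\bigr),
\]
summed over the eigenspaces $U$ of $z_Q$, where $\lam_U$ is the slope. Write
$\Phi_H=\{\al,\al'\}$. The limit $U_0$ is invariant under all $t_L$ and $w_L$, $L\in X$.
Its part where $t_H=2$ is the sum of its intersections with $\cE^{-+}$ and $\cE^{+-}$. So
$U_0$ is invariant under $s_\al$ and $s_{\al'}$ separately, and hence under the Weyl
group of $\Phi_X$. The difference of dimensions above is
$\pm\frac12\tr(s_\al-s_{\al'}|U_0)$.

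If $m_X=5$, this Weyl group is $\Sym(5)$, in which $s_\al$ and $s_{\al'}$ are conjugate.
So $\chi(z_Q)=0$. Also $\chi'(z_Q)=0$, since by Lemma \ref{modules}(iv) $z_Q$ has just
one eigenvalue of large order.

If $m_X=3$, the Weyl group is $\Sym(3)\times\Sym(3)$. Denote the trivial and the standard
representation of $\Sym(3)$ by $1$ and $2$. The operator $t_X$ equals $\kappa+2$ on
$\cE_X$. The complement of $\cE_X$ is
\[4\,(1\otimes1)\ \oplus\ 3\,(2\otimes1)\oplus3\,(1\otimes2)\ \oplus\ 2\,(2\otimes2),\]
on whose three parts $t_X$ equals $0$, $3$ and $6$. In orders $0$ and $6$ the trace above
vanishes. For the other two orders, recall that $z_Q$ is a product of the squares of
three braid reflections of $Q$. Average the homomorphism $v\det(\rho\psi(\cdot)|U)$ over
$Q\cap P$.

In order $3$, each $t_L$ has eigenvalues $0,2$ on $U_0$ with equal multiplicities, so
$|\lam_U|\leq3\eta/2$. In order $\kappa+2$, the limit $U_0$ is a sum of copies of the
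irreducible module of dimension $3$, on which $t_L$ has eigenvalues $\kappa,2,0$. So
$|\lam_U-2|\leq\xi+\eta$. The space $U_+\oplus U_-$ has dimension $6$ in order $3$, and
each of $U_\pm$ has dimension $1$ in order $\kappa+2$. Therefore
\[|\chi(z_Q)|\leq\tfrac92\eta+(\xi+\eta),\qquad|\chi'(z_Q)|\leq\xi+\eta.\]

\Step{Conclusion.} Consider the fundamental group of a punctured tubular neighbourhood of
$H$ minus the other hyperplanes of $T$. It centralises $\sig$, and it contains $z_{Q_T}$
and an element $z_Q$ for each of the six rank two flats through $H$. Its first homology
has rank $7$ and is detected rationally by $\lk$. There the sum of the six $z_Q$ equals
$z_{Q_T}+5\sig^2$. Two of the six have the form $\sig^2\tau^2$, two have $m_X=3$, and two
have $m_X=5$. Average $\chi$ and $\chi'$ over this group, choosing $\sig$ with
$\eta_\sig=\eta$ and with $\xi_\sig=\xi$ respectively. We get
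\[18\eta\leq2\eta+2\bigl(\tfrac{11}2\eta+\xi\bigr),\qquad3\xi\leq2(\xi+\eta).\]
(Each inequality is trivial if its left side is zero.) Thus $5\eta\leq2\xi\leq4\eta$, and
$\xi=\eta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reflections}]
In types $D$ and $E$, Lemma \ref{modules} shows that the eigenvalues of $\sig^2$ have
pairwise distinct multiplicities. They are therefore fixed by the Galois group, and so
equal those of the corresponding power of $\rho(\sig)$. In particular the slopes are
nonnegative. In type $F_4$ the same argument applies to the fixed space of the graph
automorphism of $E_6$, which contains $\one$. Conjugating $\psi$ by the graph
automorphism of $F_4$ gives the other class of braid reflections. In types $H_3$ and
$H_4$ we use Lemma \ref{typeH}. In each case Lemma \ref{positive}(ii) shows that
$\psi(\sig^{2k})$ is a power of a braid reflection of colour $H$. The exponent is given by
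$\lk$, and uniqueness follows from (P2).
\end{proof}

\section{Homomorphisms which are inner on every pencil}\label{S4}

The next lemma is implicit in the description by Cohen, Gijsbers and Wales \cite{CGW} of
representations of BMW algebras. We include a proof.

\begin{lemma}\label{LKrigid}
Let $\theta$ be an endomorphism of $\what A$ such that $(\theta s,\theta t)$ is conjugate
to $(s,t)$ for each pair of generators. Then $\rho\theta$ is equivalent to $\rho$.
\end{lemma}

\begin{proof}
Let $\what A$ act by $\rho\oplus\rho\theta$, and put $q_s=(s-1)(s+y)$. As the Coxeter
graph is a tree, we can choose nonzero vectors $e'_s$ such that, for each edge $\{s,t\}$,
some equivalence of $\rho$ with $\rho\theta$ on $\<s,t\>$ sends $e_{\al_s},e_{\al_t}$ to
$e'_s,e'_t$. Put $f_s=(e_{\al_s},e'_s)$. The formulas for $\rho$ give $sf_s\in\K f_s$,
$q_ss\in\K q_s$ and $q_sf_t\in\K f_s$, together with
\[
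\begin{aligned}
&tf_s=f_s,\quad q_st=q_s&&\text{if }m_{st}=2,\\
&stf_s=yf_t,\quad tf_s-sf_t\in\K f_s+\K f_t,\quad q_sts=tsq_t&&\text{if }m_{st}=3.
\end{aligned}
\]
Put $f_{\al_s}=f_s$. For each other positive root $\be$ choose $t$ with
$\<\al_t,\be\>=1$, and put $\be'=\be-\al_t$ and $f_\be=tf_{\be'}$. Let $F_d$ be the span
of the $f_\be$ of height at most $d$. We claim that, for $\be$ of height $d$ and every $s$:
\begin{itemize}
\item[(a)] if $\<\al_s,\be\>=1$ then $f_\be\equiv sf_{\be-\al_s}$ modulo $F_{d-1}$;
\item[(b)] if $\<\al_s,\be\>\geq0$ then $sf_\be\in F_d$;
\item[(c)] $q_sf_\be\in\K f_s$.
\end{itemize}
The case $d=1$ is clear, and we use induction on $d$.

For (a), suppose $s\neq t$. If $s,t$ are adjacent then $\be=\al_s+\al_t$, and the claim is
among the relations above. If they commute, both sides are congruent to
$stf_{\be-\al_s-\al_t}$. It follows that $sF_j\subset F_{j+1}$ for all $s$ and $j<d$.

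For (b), if $\<\al_s,\be\>=1$, use (a), the identity $s^2=y+(1-y)s+q_s$, and (c) in height
$d-1$. Suppose that $\<\al_s,\be\>=0$. If $s,t$ commute then
$sf_\be=tsf_{\be'}\in tF_{d-1}$. Otherwise $\ga=\be'-\al_s$ is a root orthogonal to
$\al_t$, and modulo $F_d$ we have $sf_\be\equiv stsf_\ga=tstf_\ga\in tsF_{d-2}\subset F_d$.

Claim (c) is clear unless $s,t$ are adjacent. In that case $\<\al_s,\be'\>\geq0$, so
$s^{-1}f_{\be'}\in F_{d-1}$. Then $q_sf_\be=tsq_ts^{-1}f_{\be'}\in\K tsf_t=\K f_s$.

So the $f_\be$ span a submodule of dimension at most $N$. It projects onto the first
summand, and is thus the graph of a nonzero intertwiner. By \eqref{first}, $\rho$ is
irreducible, so the intertwiner is invertible.
\end{proof}

\begin{prop}\label{inner}
Let $\Ga$ have finite index in $\ol P$, and let $\psi:\Ga\to\ol P$ be a homomorphism such
that $r_X\psi$ is conjugate to $r_X$ for every pencil $X$. Then $\psi$ is conjugation by
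an element of $\ol P$.
\end{prop}

\begin{proof}
By (P3) we may shrink $\Ga$ to a normal subgroup of $A/Z$. The map $\psi$ agrees with the
inclusion after projection to $H_1(M)$. Using $P\cong\ol P\times\Z$, lift it to a map,
still written $\psi:\Ga\to P$, which preserves $\lk$. Then $r_X\psi$ is conjugate to $r_X$
in $P_X$. Let $\iota$ be given by Proposition \ref{reflections}. By (P2), $\iota$
preserves commutation. By (P1) and (P2), it sends each commuting standard pair to a
$P$-conjugate of that pair.

Now let $Q$ be a parabolic subgroup whose colour is a pencil $X$. Let $U$ be the sum of
the eigenspaces of $z_Q$ of least slope, and average $v\det(\rho\psi(\cdot)|U)$ over
$Q\cap P$. The element $z_Q$ is a product of squares of braid reflections, whose slopes
are nonnegative. So the least slope of $z_Q$ is nonnegative. By Lemma \ref{positive}, the
closure $Q'$ of $\psi(z_Q^k)$ has colour $X$.

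If $\sig\in Q$ is a braid reflection, a power of $\iota\sig$ commutes with $\psi(z_Q^k)$
and so normalises $Q'$. By (P2) and the colours, $\iota\sig\in Q'$. By (P1) we may write
$Q'=uQu^{-1}$, with $u\in P$ chosen so that $r_X(u)$ conjugates $r_X$ to $r_X\psi$. Since
$r_X$ is injective on $Q'\cap P$, we get $\iota\sig=u\sig u^{-1}$ for all $\sig\in Q$.

By Lemma \ref{extend}, $\iota$ therefore extends to an endomorphism $\theta$ of $A$, and
each pair $(\theta s,\theta t)$ is $P$-conjugate to $(s,t)$. In the folded types, an
element of $P$ which centralises $s$ normalises the closure of $s$ in $\what A$. Being
pure, it centralises each factor of $s$. So $\theta$ extends to an endomorphism of
$\what A$ as in Lemma \ref{LKrigid}. Hence $v(\rho\theta(a)\one)$ is bounded below for
$a\in A^+$.

By Lemma \ref{positive}(i), a conjugate of $\theta$ sends each generator to a positive
element of length one, and so is a graph automorphism. As $\theta$ induces the identity on
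$W$, this graph automorphism is induced by an element of $W$ normalising $S$. That
element is trivial or the longest element. So $\theta$ is inner, and modulo $Z$ the
conjugating element is pure.

Finally, for $g\in\Ga$ the uniqueness in Proposition \ref{reflections} gives
$\iota(g\sig g^{-1})=\psi(g)(\iota\sig)\psi(g)^{-1}$. So $\theta(g)^{-1}\psi(g)$ is
central.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Take $F$ from Proposition \ref{pencils} and apply Proposition \ref{inner} to
$F_*\varphi^{-1}$.
\end{proof}

\section{Abstract commensurators}\label{S5}

Let $\ol M$ be the minimal wonderful compactification of $M$ \cite{DP}. Its boundary
divisors $D_X$ are indexed by the proper irreducible flats, and the meridians of $D_X$ are
the $z_Q$ of colour $X$. Its strata correspond to nested sets of such flats. For
reflection arrangements $\ol M$ is the log canonical model of $M$, by \cite[Theorem
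1.5]{Te}, \cite[\S6]{FS} and \cite[Theorem 1.2]{ARW}. The normalisation of $\ol M$ in a
finite cover of $M$ is toroidal, and its log canonical divisor is the pullback of that of
$\ol M$. So it is the log canonical model of the cover. Isomorphisms between finite covers
therefore extend to these compactifications and preserve their strata.

For a one-dimensional closed stratum $L$ in a boundary divisor $D$, with open part
$L^\circ$, put
\[c(D,L)=\frac{D\cdot L}{\chi(L^\circ)},\]
where $\chi$ now denotes Euler characteristic. Let $\Sigma(D)$ be the set of nonzero
values of $c(D,\cdot)$. In a finite cover these numbers are divided by the ramification
index along the divisor.

We compute them on $\ol M$. Let $\cN$ be the nested set of $L$. With $\cA$ added, it is a
tree under inclusion. Each member has rank one more than the sum of the ranks of its
children, except for one member $T$ where the excess is two. Let $X_1,\dots,X_r$ be the
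children of $T$. The $\mu$ punctures of $L^\circ$ correspond to the flats strictly between
$\bigcup X_i$ and $T$. Each of these has one irreducible component $X'$ which is not a
child, and $D_{X'}$ crosses $L$ at that puncture. If $X_i\subset X'$ for $\nu_i$ of the
punctures, then
\[\sum1_{X'}=1_T+\sum_i(\nu_i-1)1_{X_i}.\]
Here $\nu_i\geq2$, because the roots of $T$ not orthogonal to a given root span the root
space of $T$. The divisors $\sum_{X\ni H}D_X$, for $H\in\cA$, are linearly equivalent.
Intersecting them with $L$ gives
\begin{equation}\label{euler}
c(D_T,L)=\frac1{\mu-2}\quad(T\neq\cA),\qquad c(D_{X_i},L)=\frac{\nu_i-1}{\mu-2},
\end{equation}
and $c(D_X,L)=0$ for the other $X\in\cN$.

\begin{prop}\label{comm}
Let $A'$ and $A$ be groups from Theorem \ref{main}, and $\varphi:\Ga'\to\Ga$ an
isomorphism between finite index subgroups of $A'/Z'$ and $A/Z$. Then $\varphi$ is induced
by an isomorphism of Coxeter graphs followed by a standard automorphism.
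\end{prop}

\begin{proof}
By (P3) we may assume that $\Ga'$ and $\Ga$ are pure. They define covers $p:M_1\to M'$ and
$M_2\to M$. By Theorem \ref{rigid}, after composing with $\ep$ if necessary, $\varphi$ is
induced by a regular map $F:M_1\to M_2$. Apply the theorem also to $\varphi^{-1}$, and
Lemma \ref{units} to the two composites. This shows that $F$ is an isomorphism. So $A'$
also has rank $n$, and $F$ matches up the boundary strata. By the rank of a boundary
divisor we mean the rank of the flat below it.

\Step{Step 1: $F$ preserves ranks.} Suppose first that $n=3$, so both groups have type
$H_3$. Each boundary curve $D$ has a single number $c(D)$, equal on $\ol M$ to $3/4$, $1$
or $1/3$ for the types $A_1$, $A_2$, $I_2(5)$. The quantity
\[\frac1{|\chi(D^\circ)|}\sum_{D'\neq D}\frac{D\cdot D'}{c(D')}\]
is unchanged in finite covers. Its values for the three types are $8/3$, $4$ and $20/9$.
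So $F$ preserves types.

Now let $n\geq4$. For a hyperplane $H$, the set $\Sigma(D_H)$ has at least two elements,
by \eqref{euler}. In types $D$ and $E$ it contains $1$ (take $T$ of type $A_3$ with the
single child $H$) and $1/2$ (take $T$ of type $D_4$ with children $H$ and an orthogonal
hyperplane). In type $H_4$ it contains $1$ and $3/4$, from $A_3$ and $H_3$. In type $F_4$
it contains $1$ and $1/2$, from the two kinds of flat of type $B_3$.

On the other hand, every hyperplane lies in a flat $T$ of type $A_{n-1}$, or of type $B_3$
in the case of $F_4$. All the lines of such an arrangement have the same number $\mu$ of
punctures, so $\Sigma(D_T)$ has one element. Thus $F$ cannot send a divisor over such a
$D_T$ to one of rank one.

At a zero-dimensional stratum, think of each flat of the nested set as the edge joining it
to its parent. By \eqref{euler}, two of these edges $X,X'$ meet if and only if
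$c(D_X,L)\neq0$, where $L$ is the curve obtained by omitting $X'$. So $F$ preserves the
line graph of the tree. Take a point lying over a full flag
$X_1\subset\dots\subset X_{n-1}$. The tree is a path, and so is the tree at the image
point. An end edge of the latter has rank $1$ or $n-1$. If the image of $X_{n-1}$ does not
have rank $1$, then $\cA$ is an end vertex, the image is a full flag, and all the ranks
are preserved.

Taking $X_{n-1}=T$ as above, we see that $F$ preserves rank one. So does $F^{-1}$. The
argument then applies to every full flag, and every proper irreducible flat belongs to one.

\Step{Step 2: exponents.} Comparing meridians gives a bijection $\iota$ between the braid
reflections of $A'$ and those of $A$, with $\varphi(\sig^{2k})=(\iota\sig)^{2ka}$ for
suitable $k$. Here $a$ is the ratio of the two ramification indices, so
$\Sigma(D_H)=a\Sigma(D_{H'})$ for the colours $H'$ of $\sig$ and $H$ of $\iota\sig$. In each
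of our arrangements all hyperplanes are equivalent under linear symmetries. So $a$ does
not depend on $\sig$.

Let $X'$ be a pencil of $A'$, and let $L'$ be a curve given by a flag
$X'\subset X'_3\subset\dots\subset X'_{n-1}$. Its open part is $C_{X'}$. By Step 1, $F$ maps
a curve over $L'$, of degree $\delta'$ say, to a curve of degree $\delta$ over a similar
curve $L$ with open part $C_X$. Comparing Euler characteristics, and the ramification at
the punctures, we get
\[\delta(m_X-2)=\delta'(m_{X'}-2),\qquad\delta m_X=a\delta'm_{X'}.\]
Taking $m_{X'}=3$ gives $a\leq1$. By symmetry $a=1$.

\Step{Step 3: extending $\iota$.} Let $Q'$ be a parabolic subgroup of colour $X'$. The
group $Q'/Z(Q')$ acts faithfully on the hyperbolic plane covering $C_{X'}$, and its braid
reflections generate the stabilisers of the cusps. The isomorphism of curves in Step 2
lifts to an isometry onto the plane of some $Q<A$ of colour $X$. This isometry conjugates
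$\sig^{2k}$ to $(\iota\sig)^{2k}$, and hence $\sig$ to $\iota\sig$, for each braid
reflection $\sig\in Q'$. So $\iota$ is induced on $Q'$ by an isomorphism
$Q'/Z(Q')\to Q/Z(Q)$.

The relations required in Lemma \ref{extend} therefore hold modulo $Z(Q)$, and hence
exactly, by comparing lengths. By (P2), $\iota$ also preserves commutation. Thus $\iota$
extends to a homomorphism $\theta:A'\to A$, which by symmetry is an isomorphism. For
$g\in\Ga'$, the elements $\theta(g)$ and $\varphi(g)$ act in the same way on the braid
reflections. So $\theta$ induces $\varphi$.

\Step{Step 4: $\theta$ is standard.} As $\theta$ preserves braid reflections, it preserves
pure groups and induces a bijection of hyperplanes compatible with $\lk$. So $F$ pulls back
each $\al_{\theta H}/\al_{\theta K}$ to a multiple of $(\al_H/\al_K)\circ p$. Therefore $F$
covers a projective isomorphism $M'\to M$. By Lemma \ref{units} this commutes with complex
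conjugation, so it permutes chambers.

After composing with an element of $W$, it matches the fundamental chambers. It then induces
an isomorphism of Coxeter graphs, since $m_{st}$ is the number of hyperplanes through a
face. A projective map which preserves the chamber, each of its walls, and each hyperplane
through a face of codimension two is the identity, because the graph is connected. So our
map is the one given by the graph isomorphism.
\end{proof}

\section{Transvections and the proof of Theorem \ref{main}}\label{S6}

By Proposition \ref{comm}, every element of $\Comm(A/Z)$ is induced by a standard
automorphism. By (P3), $\Aut(A/Z)$ injects into $\Comm(A/Z)$. So the two groups coincide,
and consist of standard automorphisms.

The inversion acts by $-1$ on $H_1(M)$, whereas inner and graph automorphisms act by
permuting the hyperplanes. A graph automorphism which is inner on $A/Z$ permutes the
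hyperplanes as some element of $W$ normalising $S$ does. It is therefore trivial or
conjugation by $\Delta$. The latter is the nontrivial graph automorphism in types $E_6$ and
$D_n$ with $n$ odd, and is trivial in the other types. This gives the groups $\Out(A/Z)$ of
Theorem \ref{main}(ii), and the splitting in (i).

Standard automorphisms are defined on $A$, so there is a split exact sequence
\[1\to\Tv(A)\to\Aut(A)\to\Aut(A/Z)\to1.\]
Here $\Tv(A)$ is the group of automorphisms $g\mapsto g\lam(g)$ with $\lam:A\to Z$, the
\emph{transvections} of \cite[\S3]{CC}. It is shown there that $\Tv(A)$ is trivial when $A$
has cyclic abelianisation, which covers all our types except $F_4$. In type $F_4$ it is
infinite cyclic, generated by
\[s_1\mapsto s_1\Delta,\quad s_2\mapsto s_2\Delta,\quad
s_3\mapsto s_3\Delta^{-1},\quad s_4\mapsto s_4\Delta^{-1}.\]
This transvection commutes with the inner automorphisms and with $\ep$, and is inverted by
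the graph automorphism. That proves (ii). In particular, transvections and length preserving
or reversing automorphisms generate $\Aut(A(F_4))$, which decides a point left open in
\cite[\S3]{CC}.

For (iii) we use the following results of \cite{CuP}. Commensurable irreducible finite type
Artin groups have the same rank and commensurable central quotients. Moreover $A(A_n)$ is
commensurable with $A(B_n)$, and with none of the groups of Theorem \ref{main}. Proposition
\ref{comm} distinguishes those groups from one another. This completes the proof of Theorem
\ref{main}.\qed

\end{document}
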